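\documentclass[10pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{a4wide,amsmath,amssymb,amsthm}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem*{thmintro}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[prop]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[prop]{Remark}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Qb}{\overline{\Q}}
\newcommand{\Ocal}{\mathcal{O}}
\newcommand{\Ical}{\mathcal{I}}
\newcommand{\Jcal}{\mathcal{J}}
\newcommand{\Ncal}{\mathcal{N}}
\newcommand{\Ecal}{\mathcal{E}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\trop}{\operatorname{trop}}
\newcommand{\Gal}{\operatorname{Gal}}

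\title{A Runge-type inequality on products of elliptic curves, with applications to generalised Fermat equations of varying exponent}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The equation $Ax^2+By^3=Cz^n$ is expected to have only finitely many coprime solutions with $|z|\geq 2$ when the exponent $n\geq 7$ is one of the unknowns. We prove this for the solutions with $|z|^n\leq\max(x^2,|y|^3)^{1-\varepsilon}$, for every $\varepsilon>0$. We also prove that all solutions satisfy $n\ll\log|z|$, with analogous bounds in signatures $(n,n,n)$, $(n,n,2)$ and $(n,n,3)$. The coefficients are arbitrary and the results are unconditional. They follow from a height inequality, quadratic in $n$, for elliptic curves congruent modulo $n$ to a fixed one.
\end{abstract}

\section*{Introduction}

Diophantine equations become much harder when an exponent is counted among the unknowns, because the solutions are then spread over infinitely many varieties. A central example is
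\begin{equation}\label{eq23n}
Ax^2+By^3=Cz^n,\qquad \gcd(x,y)=1,\quad |z|\geq 2,
\end{equation}
where $A,B,C$ are fixed nonzero integers. For each $n\geq7$, Darmon and Granville \cite{DG} deduced from Faltings' theorem that there are finitely many solutions. The Fermat--Catalan conjecture predicts that their union over $n\geq 7$ is still finite.

We first recall what the classical methods say about the exponent, then state our results in simplified form and describe the principle of the proof.

The modular method attaches to a solution an elliptic curve $E$. For $n$ a large prime, it shows that $E[n]\cong E_0[n]$, with $E_0$ in a finite list depending on $ABC$. In general this list cannot be emptied, already for $A=B=C=1$ (see \cite{FNS}), and one is left with the Frey--Mazur conjecture. Comparing traces of Frobenius as in \cite{Ser87,KO} gives $n\leq(\sqrt\ell+1)^2$ for each prime $\ell\nmid 6ABC$ dividing $z$, hence $n\ll|z|$. When no base is fixed, linear forms in $\ell$-adic logarithms \cite{ST} also lose a power of $\ell$. A bound close to $\log|z|$ follows from Serre's effective Chebotarev theorem \cite{Ser81}, but only under the generalised Riemann hypothesis. Finally, the isogeny estimates \cite{MW,GR} bound $n$ by a power of the height $h(j_E)$. The versions known to us have exponent at least $1$, so they say nothing here because $h(j_E)\gg n$.

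Our first result is the following.

\begin{thmintro}[Simplified form of Theorem \ref{thm23n}]
Let $A,B,C$ be nonzero integers.

$(a)$ There is a constant $c$ such that every solution of \eqref{eq23n} satisfies $n\leq c\log|z|$.

$(b)$ For every $\varepsilon>0$, equation \eqref{eq23n} has only finitely many solutions $(x,y,z,n)$ with $n\geq7$ and
\[
|z|^n\leq\max(x^2,|y|^3)^{1-\varepsilon}.
\]
\end{thmintro}

In $(b)$, the three bases and the exponent all vary, with no condition on their prime factors. For instance, if the difference of a square and a cube, coprime and of size $X$, is a perfect power of exponent at least $7$, then it exceeds $X^{1-\varepsilon}$ in absolute value apart from finitely many cases.

The same proof applies to the other classical signatures.

\begin{thmintro}[Theorem \ref{thmnnr}, case of signature $(n,n,n)$]
For nonzero integers $A,B,C$, there is $c>0$ such that every solution of $Ax^n+By^n=Cz^n$ with $\gcd(x,y)=1$, $|xy|\geq2$ and $z\neq0$ satisfies $\max(|x|,|y|)\geq e^{n/c}$.
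\end{thmintro}

For Fermat's own equation, lower bounds of exponential size go back to Inkeri \cite{Ink}. They rest on the factorisation of $x^n+y^n$, which is lost for general coefficients. We know of no earlier unconditional bound that is superpolynomial in $n$ for all $A,B,C$.

We do \emph{not} prove the full Fermat--Catalan conjecture in any of these signatures: solutions with $\log|z|$ much larger than $n$ and three terms of similar size are not excluded. It would follow from Vojta's conjecture, which was announced in December 2026 without published proofs (see \cite[\S1.4]{Tur}). Nothing below depends on that announcement.

Let us explain the method. Runge's principle (see \cite{BP} for modular curves) plays a degeneration at a few places against a decomposition which is defined globally. Here, the global object is the graph of an isomorphism $E[n]\cong E_0[n]$, a Galois-stable subgroup of $E\times E_0$ with $n^2$ elements. At the real place, $E\times E_0$ maps onto a torus $(\R/\Z)^2$. Complex conjugation forces the graph, once rescaled, to lie above the single circle $s_1+s_2=0$. Most theta functions are exponentially small on a tube around this circle, so the product formula produces a section vanishing to high order on the graph. A zero estimate then gives
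\begin{equation}\label{eqintro}
n^2\,(1+\log^+|j_E|)\ll h(j_E).
\end{equation}
To reach the exponent $2$, we differentiate far more often along $E_0$ than along $E$, since each derivative costs the height of the corresponding curve.

Several ingredients are borrowed. Graphs of congruences were used by Masser and W\"ustholz \cite{MW}. Drawing a global inequality from points which are badly distributed at one degenerate place is the idea of Hindry and Silverman \cite{HS}, and the Gaussian estimate is akin to the matrix lemma \cite{Aut}. We use Laurent's interpolation determinants \cite{Lau} and Philippon's method for zero estimates \cite{Phi}. The curve $E_0$ plays the part of the anchor in Bombieri's equivariant Thue--Siegel principle \cite{Bom}. The closest recent works we know are those of Gao and Gu \cite{GG} on torsion and small points of abelian varieties, and of Sajadi \cite{Saj}, where a divisor through the graph of a congruence is used to prove a Frey--Mazur theorem over function fields.

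The paper is organised as follows. Section \ref{secnot} fixes the notations, and section \ref{sectheta} contains the local estimates on one elliptic curve. In section \ref{seckey}, they are combined into the key inequality (Proposition \ref{propkey}). Section \ref{secmod}, which is independent of sections \ref{sectheta} and \ref{seckey}, provides the curve $E_0$. The main result (Theorem \ref{thmmain}), a more precise form of \eqref{eqintro}, is proved in section \ref{secmain} and applied in section \ref{secappl}.

\section{Notations and preliminaries}\label{secnot}

\begin{itemize}
\item For a place $v$ of $\Q$, $\C_v$ is the completion of an algebraic closure of $\Q_v$, with its usual absolute value. We fix an embedding $\Qb\to\C_v$. Finite places are identified with prime numbers.
\item For a number field $F$ and a place $w$ of $F$ above $v$, we choose an embedding $F\to\C_v$ inducing $w$ and put $d_w=[F_w:\Q_v]/[F:\Q]$. Thus $\sum_{w|v}d_w=1$, and $\sum_w d_w\log|a|_w=0$ for $a\in F^*$.
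\item For $j\in\Q$ and a finite set of primes $S$,
\[
h(j)=\sum_v\log^+|j|_v,\qquad h_S(j)=\sum_{v\in S\cup\{\infty\}}\log^+|j|_v .
\]
\item For $s$ in $\R$ or $\R/\Z$, $\langle s\rangle$ is the distance from $s$ to $\Z$. We write $B_2(s)=s^2-s+1/6$ for $s \in \R$.
\end{itemize}

Let $E$ be an elliptic curve over $\Q$, with invariant $j_E$. If $v$ is finite and $|j_E|_v>1$, there is a Tate uniformisation $E(\C_v)\cong\C_v^*/q^\Z$ with $|q|=|j_E|_v^{-1}$. It is Galois-equivariant up to a character of order at most $2$. For $v=\infty$, there is a uniformisation $E(\C)\cong\C^*/q^\Z$ with $q$ \emph{real}, $0<|q|<1$, which commutes with complex conjugation, and we always use this one. For these facts, see \cite[Chapter V]{Sil}.

\begin{defi}[Local lengths and tropicalisation]
At a place $v$ as above, we put
\[
\lambda_v(E)=-\log|q|,\qquad \trop_v:E(\C_v)\to\R/\Z,\quad u\mapsto \frac{\log|u|}{\log|q|}.
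\]
At the other places, we put $\lambda_v(E)=0$. Finally, $H(E)=\sum_v\lambda_v(E)$.
\end{defi}

The homomorphism $\trop_v$ maps $E[n]$ onto $\frac1n\Z/\Z$, with kernel $\mu_n$.

\begin{lem}\label{lemreal}
After replacing $E$ by its quadratic twist by $-1$ if necessary, one has $\lambda_\infty(E)\geq\pi$ and $\lambda_\infty(E)=\log^+|j_E|+O(1)$, with an absolute implied constant.
\end{lem}

\begin{proof}
On $[-e^{-\pi},0)\cup(0,e^{-2\pi}]$, the function $j(q)=1/q+O(1)$ takes every real value. If $j_E\neq1728$, the two real curves with invariant $j_E$ are twists of each other by $-1$. The two real curves with invariant $1728$ are distinguished by the sign of the discriminant, and are given by $q=e^{-2\pi}$ and $q=-e^{-\pi}$.
\end{proof}

We denote by $\Lambda_v:E(\C_v)\setminus\{0\}\to\R$ the normalised N\'eron function, and by $\Lambda_w$ its restriction to $E(F)$ for $w|v$. We use the following properties (\cite[Chapter VI]{Sil}, \cite[Chapter 11]{Lang}).

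\begin{itemize}
\item[(N1)] If $\lambda_v=0$, then $\Lambda_v=\frac12\log^+|X|$ on a Weierstrass model over $\C_v$ with good reduction. If $\lambda_v>0$, then for $u\in\C_v^*$ and $s=\log|u|/\log|q|\in\R$,
\[
\Lambda_v(u)=\frac{\lambda_v}2B_2(s)-\log|\theta(u)|,\qquad \theta(u)=(1-u)\prod_{k\geq1}(1-q^ku)(1-q^k/u).
\]
In particular $\Lambda_v\geq-b_v$ for constants $b_v\geq0$ depending on $E$, almost all zero.
\item[(N2)] If a function $g$ has divisor $\sum n_P(P)$, then $\log|g|+\sum n_P\Lambda_v(\,\cdot-P)$ is constant.
\item[(N3)] For a nonzero torsion point $P\in E(F)$, one has $\sum_wd_w\Lambda_w(P)=0$.
\end{itemize}

\section{Definition and properties of theta sections}\label{sectheta}

In this section, $0<\kappa\leq\log2$ and $E$ is an elliptic curve over $\Q$ with $\lambda_\infty(E)\geq\kappa$. Every nonzero $\lambda_v(E)$ is then at least $\kappa$. We fix a Weierstrass equation, with discriminant $\Delta$ and invariant differential $\omega$.

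\begin{defi}[Metrised line bundle]
Let $m\geq2$ be an integer such that $t=m^2$ satisfies $\kappa t\geq2$. We put $L=\Ocal([m]^*(0))$, a line bundle of degree $t$. Its sections are the functions $f$ with at most simple poles on $E[m]$, and their norm at $v$ is
\[
\|f\|_v(P)=|f(P)|_v\,e^{-\Lambda_v(mP)},
\]
extended by continuity. We write $\|f\|_{v,\sup}$ for the supremum on $E(\C_v)$.
\end{defi}

Below, $F$ is a number field over which all the points considered are defined. We need two bases of $H^0(E,L)$. The first one is global and has bounded height.

\begin{lem}\label{lembasis}
$(a)$ There is a basis $(f_a)_{a\in E[m]}$ of $H^0(E_F,L)$ such that
\[
\sum_wd_w\log\|f_a\|_{w,\sup}\leq b,
\]
where $b$ depends on $E$ but not on $m$.

$(b)$ If $x$ is a torsion point and $e$ is an $F$-rational frame of $L$ near $x$, then $\sum_wd_w\log\|e\|_w(x)=0$.
\end{lem}

\begin{proof}
Choose $f_a$ with divisor $[m]^*(a)-[m]^*(0)$. Translation by $E[m]$ acts on $f_a$ through the Weil pairing with $a$. These $t$ characters are distinct, so the $f_a$ form a basis. We have $f_a^m=g_a\circ[m]$ for a function $g_a$ with divisor $m(a)-m(0)$. By (N2), there are constants $c_{a,w}$ such that
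\[
\log|f_a(P)|_w=\Lambda_w(mP)-\Lambda_w(mP-a)+c_{a,w}.
\]
Evaluating at a torsion point $P$ with $mP\notin\{0,a\}$, the product formula and (N3) give $\sum_wd_wc_{a,w}=0$. As $\log\|f_a\|_w(P)=c_{a,w}-\Lambda_w(mP-a)$, part $(a)$ holds with $b=\sum_vb_v$.

By the product formula, the sum in $(b)$ does not depend on $e$. For $e=f_a$ with $a\neq mx$, it vanishes by (N3).
\end{proof}

The second basis is local, and each of its elements is concentrated above one point of $\R/\Z$.

\begin{lem}\label{lemgauss}
Assume that $\lambda=\lambda_v(E)>0$, and put $\xi_k=(m/2-k)/t$. There is a basis $(\vartheta_k)_{0\leq k<t}$ of $H^0(E_{\C_v},L)$ with the following properties.

$(a)$ The coordinates of any section $f$ in this basis have absolute value at most $\|f\|_{v,\sup}$.

$(b)$ For every $P\in E(\C_v)$, one has $\|\vartheta_k\|_v(P)\leq3\exp\left(-\frac{\lambda t}2\langle\trop_vP-\xi_k\rangle^2\right)$.
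\end{lem}

\begin{proof}
Since $\theta(qu)=-u^{-1}\theta(u)$, the map $f\mapsto f(u)\theta(u^m)$ identifies the sections of $L$ with the analytic functions $\Theta=\sum_{l\in\Z}c_lu^l$ on $\C_v^*$ such that
\begin{equation}\label{eqrec}
c_{l+t}=(-1)^mq^{\,l+m(m-1)/2}c_l\qquad(l\in\Z).
\end{equation}
With $s=\log|u|/\log|q|$, property (N1) gives
\begin{equation}\label{eqnorm}
\|f\|_v(u)=|\Theta(u)|\,e^{-\lambda B_2(ms)/2}.
\end{equation}
Completing the square, we obtain
\[
|c_lu^l|\,e^{-\lambda B_2(ms)/2}=\gamma_l\,e^{-\lambda t(s-\xi_l)^2/2},\qquad \gamma_l=|c_l|\,e^{\lambda t\xi_l^2/2-\lambda/12}.
\]
Relation \eqref{eqrec} gives $\gamma_{l+t}=\gamma_l$, and Cauchy's inequality on the circle $s=\xi_l$ gives $\gamma_l\leq\|f\|_{v,\sup}$.

Let $\vartheta_k$ be a solution of \eqref{eqrec} supported on $l\equiv k \bmod t$, scaled so that $\gamma_k=1$. This scaling is possible at a finite place too, because the required absolute value is a rational power of $|q|$. Part $(a)$ follows. For $(b)$, put $\delta=\langle s-\xi_k\rangle$. As $\lambda t\geq2$,
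\[
\|\vartheta_k\|_v(u)\leq\sum_{i\in\Z}e^{-\lambda t(s-\xi_k+i)^2/2}\leq2e^{-\lambda t\delta^2/2}\sum_{i\geq0}e^{-i^2}\leq3e^{-\lambda t\delta^2/2}.\qedhere
\]
\end{proof}

We now bound Taylor coefficients. For $0<\varepsilon\leq1$, we put $R_v=1$ if $v$ is finite, and
\begin{equation}\label{eqR}
\log R_\infty=\varepsilon t\left(\frac1\kappa+\frac12\log\frac1\varepsilon\right).
\end{equation}

\begin{lem}\label{lemcauchy}
For every place $v$ and every $x\in E(\C_v)$, there are an analytic coordinate $z$ centred at $x$ and an analytic frame $e_v$ of $L$ with $\|e_v\|_v(x)=1$ satisfying the following. Write $\omega=\rho_v\,dz$ at $x$, and $f/e_v=\sum_\alpha f^{(\alpha)}z^\alpha$ for a section $f$.

$(a)$ The number $|\rho_v|$ is independent of $x$ and $m$, and $-\sum_v\log|\rho_v|\leq C_0H(E)$, where $C_0>0$ depends only on $\kappa$.

$(b)$ For $\alpha\leq\varepsilon t$, one has $|f^{(\alpha)}|\leq R_v\|f\|_{v,\sup}$.

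$(c)$ If $\lambda_v>0$ and $\alpha\leq\varepsilon t$, one has $|\vartheta_k^{(\alpha)}|\leq3R_v\exp\left(-\frac{\lambda_vt}4\langle\trop_vx-\xi_k\rangle^2\right)$.
\end{lem}

\begin{proof}
Suppose first that $\lambda_v=0$. Take a model with good reduction over $\C_v$, with formal parameter $z_0=-X/Y$. Then $z(P)=z_0(P-x)$ identifies the residue disc of $x$ with the disc $|z|<1$. We take $e_v(P)=1/z_0(mP)$ if $mx$ reduces to $0$, and $e_v=1$ otherwise. By (N1), this frame has norm $1$ on the whole disc, and $(b)$ is Cauchy's inequality.

Suppose next that $v$ is finite and $\lambda_v>0$. Let $u_0$ be a lift of $x$ and $z=u/u_0-1$. By \eqref{eqnorm}, a constant multiple of $1/\theta(u^m)$ is a frame of norm $1$ on $|z|<1$. As $\trop_v$ is constant on this disc, $(b)$ and $(c)$ follow from Cauchy's inequality and Lemma \ref{lemgauss}.

Finally, let $v=\infty$, $\lambda=\lambda_\infty$ and $z=\log(u/u_0)$. By \eqref{eqnorm}, for a suitable real $\beta$, a constant multiple $e_\infty$ of $e^{\beta z}/\theta(u^m)$ has norm $\exp(-t(\operatorname{Re}z)^2/2\lambda)$. Cauchy's inequality on $|z|=\sqrt\varepsilon$ gives
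\[
|f^{(\alpha)}|\leq\varepsilon^{-\alpha/2}e^{\varepsilon t/2\lambda}\sup_{|z|=\sqrt\varepsilon}\|f\|_\infty,
\]
whence $(b)$. For $P$ on this circle, $\langle\trop_\infty P-\trop_\infty x\rangle\leq\sqrt\varepsilon/\lambda$, so
\[
\langle\trop_\infty P-\xi_k\rangle^2\geq\tfrac12\langle\trop_\infty x-\xi_k\rangle^2-\varepsilon/\lambda^2.
\]
Inserting this in Lemma \ref{lemgauss} $(b)$ costs a second factor $e^{\varepsilon t/2\lambda}$, and gives $(c)$.

It remains to prove $(a)$. In each case, $dz$ agrees at $x$ with the invariant differential of a local Weierstrass model. The discriminant $\Delta_v$ of this model is a unit if $\lambda_v=0$, and is $q\prod_k(1-q^k)^{24}$ otherwise. As $\Delta\,\omega^{\otimes12}$ does not depend on the model, $\rho_v^{12}=\Delta_v/\Delta$. The product formula then yields
\[
-12\sum_v\log|\rho_v|=-\sum_v\log|\Delta_v|\leq H(E)-24\sum_{k\geq1}\log(1-e^{-k\kappa}),
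\]
and we conclude because $H(E)\geq\kappa$.
\end{proof}

\section{The key inequality}\label{seckey}

\begin{prop}[Key inequality]\label{propkey}
Let $0<\kappa\leq\log2$. Let $E_1,E_2$ be elliptic curves over $\Q$, not isogenous over $\Qb$, with $\lambda_\infty(E_i)\geq\kappa$. Let $v$ be a place such that $\lambda_v(E_1)$ and $\lambda_v(E_2)$ are positive. Let $G$ be a finite Galois-stable subgroup of $(E_1\times E_2)(\Qb)$, on which both projections are injective, such that
\begin{equation}\label{eqtube}
\trop_vx_1+\trop_vx_2=0\qquad\text{for all }(x_1,x_2)\in G.
\end{equation}
Then, for an effective constant $C(\kappa)$,
\[
|G|\leq C(\kappa)\,\frac{H(E_1)}{\lambda_v(E_1)}\cdot\frac{H(E_2)}{\lambda_v(E_2)}.
\]
\end{prop}

\begin{rem}
The bound is linear in each height separately. A bound in terms of $\max_iH(E_i)^2$ would be of no use for the logarithmic estimates of section \ref{secappl}.
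\end{rem}

Given $T_1,T_2>0$, the \emph{weight} of $\alpha\in\N^2$ is $|\alpha|_T=\alpha_1/T_1+\alpha_2/T_2$. We say that a section of a line bundle on $E_1\times E_2$ \emph{vanishes to weight $\sigma$} at $x=(x_1,x_2)$ if all its Taylor coefficients of weight at most $\sigma$ are zero. The expansion is taken in any frame and with any local coordinates on $E_1$ and $E_2$. The notion does not depend on these choices. Indeed, changing them multiplies the coefficient of index $\alpha$ by a nonzero constant, and adds a combination of coefficients of indices $\beta\neq\alpha$ with $\beta_1\leq\alpha_1$ and $\beta_2\leq\alpha_2$.

Proposition \ref{propkey} results from the next two lemmas. Let $\eta\in(0,1)$, and let $U$ be a large real parameter. We put
\[
H_i=H(E_i),\quad m_i=\left\lceil\sqrt{U/\lambda_v(E_i)}\,\right\rceil,\quad t_i=m_i^2,\quad\varepsilon_i=\eta\,\frac{\lambda_v(E_i)}{H_i},\quad T_i=\varepsilon_it_i .
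\]
We denote by $L_i$ the line bundle on $E_i$ attached to $m_i$. The curves and $G$ stay fixed while $U\to\infty$, so that
\begin{equation}\label{eqparam}
\lambda_v(E_i)\,t_i\geq U,\qquad T_iH_i=\eta U+o(U).
\end{equation}

\begin{lem}[Auxiliary section]\label{lemaux}
Under the hypotheses of Proposition \ref{propkey}, there is an effective $\eta$ depending only on $\kappa$ such that, for all large $U$, some nonzero section of $L_1\boxtimes L_2$ vanishes to weight $1$ at every point of $G$.
\end{lem}

\begin{proof}
Assume that there is no such section. Let $F$ be a number field containing the coordinates of $G$ and of the $E_i[m_i]$, and put $D=t_1t_2$. At each $x\in G$, choose an $F$-rational frame $e_x$, product of frames of $L_1$ and $L_2$. Choose also $F$-rational local parameters $\zeta_i$ on $E_i$ with $d\zeta_i=\omega_i$ at $x_i$. For $|\alpha|_T\leq1$, let $\phi_{x,\alpha}(f)$ be the coefficient of $\zeta_1^{\alpha_1}\zeta_2^{\alpha_2}$ in $f/e_x$.

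By assumption, these linear forms span the dual of $H^0(L_1\boxtimes L_2)$. We list them by nondecreasing $\alpha_1+\alpha_2$, and keep each form which is not a combination of the earlier ones. This leaves a set $I$ of $D$ indices. Denoting by $f_a$ the $D$ products of the sections of Lemma \ref{lembasis}, we get
\[
\Xi=\det\big(\phi_{x,\alpha}(f_a)\big)_{(x,\alpha)\in I,\;a}\in F^*.
\]

\emph{Change of coordinates.} Let $w$ be a place of $F$. Let $\phi^w_{x,\alpha}$ be the analogous forms defined by the frames and coordinates of Lemma \ref{lemcauchy}, and $\Xi_w$ the corresponding determinant, with the same set $I$. The two families of forms are related by a triangular transformation, as explained above. Hence $\phi_{x,\alpha}=c\,\phi^w_{x,\alpha}$ modulo earlier forms, where
\[
|c|_w=\|e_x\|_w(x)^{-1}|\rho_{1,w}|^{-\alpha_1}|\rho_{2,w}|^{-\alpha_2}.
\]
By the choice of $I$, every earlier form is a combination of earlier forms indexed by $I$. Therefore $\Xi$ is $\Xi_w$ times the product of the constants $c$. We sum over $w$, using the product formula, Lemma \ref{lembasis} $(b)$, Lemma \ref{lemcauchy} $(a)$ and $\alpha_i\leq T_i$. This gives
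\begin{equation}\label{eqlower}
0\leq\frac1D\sum_wd_w\log|\Xi_w|_w+C_0(T_1H_1+T_2H_2).
\end{equation}

\emph{Places not above $v$.} Put $N_w=D!$ if $w$ is archimedean and $N_w=1$ otherwise. Let $R_{i,w}$ be the constant of Lemma \ref{lemcauchy} for $E_i$ and $\varepsilon_i$. By part $(b)$ of that lemma,
\begin{equation}\label{eqaway}
|\Xi_w|_w\leq N_w\,(R_{1,w}R_{2,w})^D\prod_a\|f_a\|_{w,\sup}.
\end{equation}

\emph{Places above $v$.} As $G$ is Galois-stable, its image in $(E_1\times E_2)(\C_v)$ is the same for every embedding of $F$. Hence \eqref{eqtube} holds at every $w|v$. For $k=(k_1,k_2)$, let $\vartheta_k$ be the product of the sections of Lemma \ref{lemgauss} on $E_1$ and $E_2$, with centres $\xi_{1,k_1}$ and $\xi_{2,k_2}$. For every $x\in G$, relations \eqref{eqparam} and \eqref{eqtube} give
\[
\sum_{i=1}^2\frac{\lambda_v(E_i)t_i}4\langle\trop_vx_i-\xi_{i,k_i}\rangle^2\geq\frac U8\langle\xi_{1,k_1}+\xi_{2,k_2}\rangle^2 .
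\]
The right-hand side does not depend on $x$. By Lemma \ref{lemcauchy} $(c)$, the whole column of index $k$ of the matrix $(\phi^w_{x,\alpha}(\vartheta_k))$ is thus bounded by
\[
9R_{1,w}R_{2,w}\exp\left(-\tfrac U8\langle\xi_{1,k_1}+\xi_{2,k_2}\rangle^2\right).
\]
The matrix defining $\Xi_w$ is the product of this one and of the matrix expressing the $f_a$ in terms of the $\vartheta_k$. The latter is controlled by Lemma \ref{lemgauss} $(a)$, so
\begin{equation}\label{eqabove}
|\Xi_w|_w\leq N_w^2\,(9R_{1,w}R_{2,w})^D\exp\Big(-\frac U8\sum_k\langle\xi_{1,k_1}+\xi_{2,k_2}\rangle^2\Big)\prod_a\|f_a\|_{w,\sup}.
\end{equation}
The centres are equally spaced in $\R/\Z$, so the mean of $\langle\xi_{1,k_1}+\xi_{2,k_2}\rangle^2$ over $k$ tends to $1/12$.

\emph{Conclusion.} We insert \eqref{eqaway} and \eqref{eqabove} in \eqref{eqlower}. The norms of the $f_a$ contribute $O(1)$ by Lemma \ref{lembasis} $(a)$, and the factorials contribute $O(\log U)$. With \eqref{eqR}, there remains
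\[
\frac U{96}\leq\sum_{i=1}^2T_i\left(C_0H_i+\frac1\kappa+\frac12\log\frac1{\varepsilon_i}\right)+o(U).
\]
Now $H_i\geq\lambda_v(E_i)\geq\kappa$, hence $\log(1/\varepsilon_i)\leq\log(1/\eta)+H_i/\kappa$. Each bracket is therefore at most $C_1H_i\log(e/\eta)$, with $C_1$ depending only on $\kappa$. By \eqref{eqparam},
\[
\frac1{96}\leq2C_1\eta\log(e/\eta)+o(1).
\]
If $\eta$ is small enough in terms of $\kappa$, this fails for all large $U$.
\end{proof}

The second lemma is a weighted zero estimate. Its proof follows Philippon \cite{Phi}, with the derivatives of a section handled as in \cite{ELN}.

\begin{lem}[Zero estimate]\label{lemzero}
Let $E_1,E_2$ be non-isogenous complex elliptic curves, $L_i$ a line bundle of degree $t_i$ on $E_i$, and $0<T_i\leq t_i$. Let $G$ be a finite subgroup of $X=E_1\times E_2$ on which both projections are injective. If a nonzero section $f$ of $L=L_1\boxtimes L_2$ vanishes to weight $1$ at every point of $G$, then
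\[
|G|\leq8\,\frac{(t_1+4)(t_2+4)}{T_1T_2}.
\]
\end{lem}

\begin{proof}
Let $\partial_1,\partial_2$ be nonzero invariant vector fields along the two factors. For $\sigma\geq0$, let $\mathcal D_\sigma$ be the sheaf of differential operators on $L$ spanned over $\Ocal_X$, in a local frame, by the $\partial^\alpha$ with $|\alpha|_T\leq\sigma$. By Leibniz' rule, it is well defined and is an iterated extension of copies of $\Ocal_X$. Applying these operators to $f$ gives a subsheaf $\Ical_\sigma\otimes L$ of $L$. The zero set $V(\Ical_\sigma)$ of the ideal $\Ical_\sigma$ is the set of points where $f$ vanishes to weight $\sigma$.

Let $M=\Ocal(2(0))\boxtimes\Ocal(2(0))$. It is globally generated and $H^1(X,M)=0$. Hence $\mathcal D_\sigma\otimes M$ is globally generated, and so is its quotient $\Ical_\sigma\otimes L\otimes M$. A translation $\tau_y$ changes $L\otimes M$ by an element of $\operatorname{Pic}^0(X)$, and every twist of $M$ by such an element is globally generated. It follows that $\tau_y^*\Ical_\sigma\otimes L\otimes M^2$ is globally generated for every $y\in X$.

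Put $Z_\sigma=\{y\in X : y+G\subset V(\Ical_\sigma)\}$. Then $0\in Z_1\subset Z_{1/2}\subset Z_0$ and $\dim Z_0\leq1$. Thus $\dim Z_\sigma=\dim Z_{\sigma+1/2}$ for some $\sigma\in\{0,1/2\}$. Let $Y$ be a component of $Z_{\sigma+1/2}$ of maximal dimension, $X_0$ the neutral component of its stabiliser, and
\[
\Jcal=\sum_{y\in Y+G}\tau_y^*\Ical_\sigma .
\]
This ideal is invariant under $X_0$, and $\Jcal\otimes L\otimes M^2$ is globally generated. Its zero set is $\{a : a+Y\subset Z_\sigma\}$. For such an $a$, the translate $a+Y$ is one of the finitely many components of $Z_\sigma$, so $V(\Jcal)$ is a finite union of cosets of $X_0$. Moreover $Y+G\subset V(\Ical_{\sigma+1/2})$, so every germ of $\Jcal$ at a point of $G+X_0$ vanishes there to weight $1/2$.

As $E_1$ and $E_2$ are not isogenous, $X_0$ is either zero or one of the two factors.

If $X_0=0$, two general sections of $\Jcal\otimes L\otimes M^2$ have no common component. Both have order at least $1/2$ at each point of $G$ when the coordinates are given the weights $1/T_1$ and $1/T_2$. Their intersection multiplicity there is thus at least $T_1T_2/4$, and
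\[
|G|\,T_1T_2/4\leq(L\otimes M^2)^2=2(t_1+4)(t_2+4).
\]

If $X_0=0\times E_2$, some section of $\Jcal\otimes L\otimes M^2$ has nonzero restriction to $E_1\times0$. This restriction has $t_1+4$ zeros, and has order at least $T_1/2$ at each of the $|G|$ points $(x_1,0)$, $x\in G$. Hence $|G|\leq2(t_1+4)/T_1$, which is stronger than required. The last case is symmetric.
\end{proof}

\begin{proof}[Proof of Proposition \ref{propkey}]
We apply Lemma \ref{lemzero} to the section of Lemma \ref{lemaux} and let $U\to\infty$. This gives $|G|\leq8/(\varepsilon_1\varepsilon_2)$, which is the result with $C(\kappa)=8/\eta^2$.
\end{proof}

\section{Reminders and complements on level lowering}\label{secmod}

\begin{defi}[Curves of type $(S,n)$]
Let $S$ be a finite set of primes and $n\geq1$. An elliptic curve $E$ over $\Q$ is \emph{of type $(S,n)$} if, at every prime $\ell\notin S$, it has either good reduction, or multiplicative reduction with $n\mid\ord_\ell(j_E)$.
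\end{defi}

For such a curve, $E[n]$ is unramified at the primes outside $S$ not dividing $n$, by the theory of the Tate curve. If $p\notin S$ and $p^k\mid n$, then $E[p^k]$ is also finite flat at $p$: in the multiplicative case, the Tate parameter is a unit times a $p^k$-th power.

For fixed $n$, we have the argument of Darmon and Granville \cite{DG}.

\begin{lem}\label{lemDG}
For fixed $S$ and $n\geq7$, the curves of type $(S,n)$ have finitely many $j$-invariants.
\end{lem}

\begin{proof}
The field $\Q(E[n])$ has bounded degree and is unramified outside a fixed finite set. By Hermite's theorem, it belongs to a finite list. The curve $E$ gives a point of $X(n)$ over this field, and $X(n)$ has genus at least $2$. Faltings' theorem concludes.
\end{proof}

For large primes, we use the following known results.

\begin{itemize}
\item[(M1)] For $E$ over $\Q$ and $p>163$, the module $E[p]$ is irreducible \cite{Maz}.
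\item[(M2)] If moreover $E$ is of type $(S,p)$ and $p\notin S$, then $E[p]$ arises from a newform of weight $2$, trivial character and level dividing $\prod_{v\in S}v^8$ (modularity \cite{BCDT} and level lowering \cite{Rib}).
\item[(M3)] Let $p\geq5$ be a prime outside $S$. Let $\bar\rho:\Gal(\Qb/\Q)\to\operatorname{GL}_2(\mathbb F_p)$ be modular, unramified outside $S\cup\{p\}$, finite flat at $p$, of cyclotomic determinant, and absolutely irreducible over the quadratic subfield of $\Q(\mu_p)$. Let $R$ be the universal ring for the deformations which are unramified outside $S\cup\{p\}$, flat at $p$ and of cyclotomic determinant. Then $R$ is isomorphic to the $\Z_p$-subalgebra of $\prod_g\Qb_p$ generated by the $(a_\ell(g))_g$, $\ell\notin S\cup\{p\}$. Here $g$ runs through the newforms of weight $2$ and trivial character, with level supported on $S$, which lift $\bar\rho$ \cite{Wil,TW,Dia96,Dia97}.
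\item[(M4)] In (M3), the exponent of $v\in S$ in the level of $g$ exceeds its exponent in the conductor of $\bar\rho$ by at most $2$ \cite{Car}.
\end{itemize}

For prime $n$, the next proposition is the usual outcome of the modular method. The use of (M3) for prime powers is in the spirit of Dahmen and Yazdani \cite{DY}.

\begin{prop}\label{propanchor}
There are an effective $p_0(S)$ and a computable finite set $\Ecal(S)$ of elliptic curves over $\Q$, with good reduction outside $S$, with the following property. If $n>1$ has no prime factor $\leq p_0(S)$ and $E$ is of type $(S,n)$, then $E[n]\cong E_0[n]$ as Galois modules for some $E_0\in\Ecal(S)$.
\end{prop}

\begin{proof}
Let $\Ncal$ be the finite, Galois-stable set of newforms of weight $2$, trivial character and level dividing $\prod_{v\in S}v^{10}$. Let $\Ecal(S)$ consist of one elliptic curve attached to each rational form in $\Ncal$. Choose a finite set $\Sigma$ of primes outside $S$ such that the coefficients $(a_\ell)_{\ell\in\Sigma}$ separate the elements of $\Ncal$. We take $p_0$ larger than $163$, than the primes of $S\cup\Sigma$, and than the absolute norms of all the numbers
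\[
a_\ell(f)-a_\ell(g),\qquad a_\ell(f)-a\qquad(f,g\in\Ncal,\ \ell\in\Sigma,\ a\in\Z,\ |a|\leq\ell+1).
\]

Let $p^k$ be a prime power exactly dividing $n$. By (M1) and (M2), $E[p]$ arises from some $f\in\Ncal$. For $\ell\in\Sigma$, the trace of Frobenius at $\ell$ on $E[p]$ is $a_\ell(E)$ if $E$ has good reduction at $\ell$, and $\pm(\ell+1)$ otherwise. By the choice of $p_0$, the coefficient $a_\ell(f)$ is equal to this integer. The second case is excluded by $|a_\ell(f)|\leq2\sqrt\ell$. Thus $a_\ell(f)=a_\ell(E)$ for all $\ell\in\Sigma$. This shows that $f$ is rational and does not depend on $p$. For the corresponding $E_0\in\Ecal(S)$, irreducibility gives $E[p]\cong E_0[p]$.

We check that (M3) applies to $E[p]$. Being odd and irreducible, it is absolutely irreducible. If it became absolutely reducible over the quadratic subfield of $\Q(\mu_p)$, it would be induced from that field. Every element acting nontrivially on the field would then have projective order $2$. But a lift of a generator of tame inertia at $p$ is such an element, and its projective order is at least $p-1$ since $E_0$ has good reduction at $p$.

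By (M4), the forms $g$ of (M3) belong to $\Ncal$. By the choice of $p_0$, the only one is $f$, so $R=\Z_p$. There is therefore a single deformation of the prescribed type to $\Z/p^k\Z$, and $E[p^k]\cong E_0[p^k]$. We conclude by the Chinese remainder theorem.
\end{proof}

\section{The main result: a height inequality quadratic in the exponent}\label{secmain}

\begin{thm}\label{thmmain}
For every finite set of primes $S$, there are constants $c,c'$ depending only on $S$ with the following property. Let $E$ be an elliptic curve over $\Q$ and $n\geq 1$. Assume that:

\textbf{(H1)} $E$ is of type $(S,n)$.

\textbf{(H2)} $E$ has bad reduction at some prime outside $S$.

\noindent Write $Z^n$, with $Z\geq2$, for the prime-to-$S$ part of the denominator of $j_E$. Then:

\textbf{(R1)} $n^2\,(1+h_S(j_E))\leq c\,h(j_E)$.

\textbf{(R2)} $n\leq c'\log Z$. Moreover, if $n\geq c'$, then $1+h_S(j_E)\leq c'(\log Z)/n$.

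\noindent If $n$ is restricted to cube-free integers, in particular to primes, the constants are effective.
\end{thm}

\begin{rem}
$(a)$ Inequality (R1) has two consequences. The height of $E$ is at least a constant times $n^2$, and the places of $S\cup\{\infty\}$ carry at most a proportion $c/n^2$ of this height.

$(b)$ Hypothesis (H2) cannot be removed, because a curve with good reduction outside $S$ is of type $(S,n)$ for every $n$.

$(c)$ The only ineffective step is Lemma \ref{lemDG}, which serves to discard high powers of small primes in $n$.
\end{rem}

\begin{proof}[Proof of Theorem \ref{thmmain}]
Implied constants depend only on $S$. Let $\Ecal'$ consist of the curves of $\Ecal(S)$ and their twists by $-1$. Let $\kappa$ be the minimum of $\log2$ and of the $\lambda_\infty(E_0)$, $E_0\in\Ecal'$. Whenever $E_0\in\Ecal'$ has potentially good reduction at $v\in S$, we fix a finite extension of $\Q_v$ over which its reduction is good, and call $Q(E_0,v)$ the order of the residue field. Choose $p_1\geq p_0(S)$ larger than all the $(\sqrt{Q(E_0,v)}+1)^2$ and than $v^2$ for all $v\in S$.

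\emph{Small prime factors.} Write $n=n_0n_1$, where the prime factors of $n_0$ are at most $p_1$ and those of $n_1$ are larger. If $n_0$ is cube-free, it is effectively bounded. Otherwise, $E$ is of type $(S,p^3)$ for some $p\leq p_1$. Then $j_E$ lies in a finite set by Lemma \ref{lemDG}, and $n$ is bounded because $n\log2\leq h(j_E)$ by (H2). So $n_0\ll1$, and it suffices to prove (R1) with $n_1$ in place of $n$. This is clear if $n_1=1$, and we assume $n_1>1$.

By Proposition \ref{propanchor}, there is a Galois isomorphism $\psi:E[n_1]\to E_0[n_1]$. Twisting both curves by $-1$ if necessary, we may assume that $E_0\in\Ecal'$ and that $E$ satisfies the conclusion of Lemma \ref{lemreal}. This does not change the $j$-invariants. The two curves are not isogenous over $\Qb$, since $j_{E_0}$ is integral outside $S$ and $j_E$ is not.

\emph{Comparison of the tropicalisations.} Let $v\in S\cup\{\infty\}$ be such that $\lambda_v(E)>0$. We claim that $\lambda_v(E_0)>0$, and that $\psi$ maps the kernel $\mu_{n_1}$ of $\trop_v$ on $E[n_1]$ onto its kernel on $E_0[n_1]$.

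If $v=\infty$, both uniformisations commute with complex conjugation, which acts by $-1$ on $\mu_{n_1}$ and trivially on the quotient. As $n_1$ is odd, both kernels are the $(-1)$-eigenspaces, and the claim follows.

If $v\in S$, the local Galois group acts by $\delta\chi$ on $\mu_{n_1}\subset E[n_1]$ and by $\delta$ on the quotient, where $\chi$ is cyclotomic and $\delta^2=1$. Suppose that $E_0$ has potentially good reduction at $v$. Put $Q=Q(E_0,v)$ and let $p\mid n_1$ be prime. A Frobenius element of the extension fixed above has trace $\pm(Q+1)$ on $E[p]$. Its trace on $E_0[p]$ is given by an integer of absolute value at most $2\sqrt Q$. This forces $p\leq(\sqrt Q+1)^2$, a contradiction. Hence $\lambda_v(E_0)>0$. Now let $\sigma$ be a Frobenius element over $\Q_v$. For both curves, $\sigma^2$ acts by $v^2$ on $\mu_{n_1}$ and trivially on the quotient. As $v^2-1$ is prime to $n_1$, both kernels are the images of $\sigma^2-1$, and the claim is proved.

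\emph{Application of the key inequality.} By the claim, $\trop_v\circ\,\psi=k\trop_v$ on $E[n_1]$ for some integer $k$ prime to $n_1$. The group
\[
G=\{(kx,-\psi(x)) : x\in E[n_1]\}\subset E\times E_0
\]
is Galois-stable, has order $n_1^2$, projects injectively to both factors and satisfies \eqref{eqtube}. As $E_0$ lies in a fixed finite set, Proposition \ref{propkey} gives
\[
n_1^2\,\lambda_v(E)\ll H(E).
\]
We sum over $v\in S\cup\{\infty\}$. By Lemma \ref{lemreal}, the sum of these $\lambda_v(E)$ is $\gg1+h_S(j_E)$, and $H(E)=h(j_E)+O(1)\ll h(j_E)$. This proves (R1).

Finally, $h(j_E)=h_S(j_E)+n\log Z$. If $n^2\geq2c$, then (R1) gives $h_S(j_E)\leq h(j_E)/2$, so $h(j_E)\leq2n\log Z$. Using (R1) again,
\[
1+h_S(j_E)\leq2c\,(\log Z)/n,
\]
and in particular $n\leq2c\log Z$. If $n^2<2c$, then $n\ll\log Z$ because $Z\geq2$. This proves (R2).
\end{proof}

\section{Applications to generalised Fermat equations}\label{secappl}

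In this section, $A,B,C$ are nonzero integers. In the proofs of Theorems \ref{thm23n} and \ref{thmnnr}, $S$ is the set of primes dividing $6ABC$. We use Shafarevich's theorem, made effective by Coates \cite{Coa}: the elliptic curves over $\Q$ with good reduction outside $S$ have finitely many $j$-invariants.

\subsection{The signature $(2,3,n)$}

\begin{thm}\label{thm23n}
There is a constant $c=c(A,B,C)$, effective if $n$ is restricted to cube-free integers, such that the following holds for the integer solutions of
\[
Ax^2+By^3=Cz^n,\qquad\gcd(x,y)=1,\quad|z|\geq2,\quad n\geq 1.
\]

$(a)$ One has $n\leq c\log|z|$.

$(b)$ If $n\geq c$, then $\max(x^2,|y|^3)\leq|z|^{n+c/n}$.

$(c)$ For every $\varepsilon>0$, only finitely many solutions $(x,y,z,n)$ with $n\geq7$ satisfy
\[
|z|^n\leq\max(x^2,|y|^3)^{1-\varepsilon}.
\]
\end{thm}

\begin{proof}
Consider the curve $E:Y^2=X^3+3ABy\,X+2A^2Bx$. Its invariants are
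\[
c_4=-144ABy,\qquad\Delta=-1728A^3B^2Cz^n,\qquad j_E=1728\frac{By^3}{Cz^n}=1728-1728\frac{Ax^2}{Cz^n}.
\]
A prime outside $S$ dividing $z$ does not divide $y$, so $E$ is of type $(S,n)$. The value of $j_E$ determines $(x^2:y^3)$. As $\gcd(x,y)=1$ and $|z|\geq2$, it comes from only finitely many solutions $(x,y,z,n)$.

If all the prime factors of $z$ lie in $S$, then $j_E$ belongs to a computable finite set. So $n$ is bounded, and $(a)$ and $(b)$ hold once $c$ is large enough.

Otherwise, Theorem \ref{thmmain} applies with $Z$ the prime-to-$S$ part of $|z|$, and (R2) gives $(a)$. The two expressions for $j_E$ give, for $n$ large,
\[
\log^+\frac{\max(x^2,|y|^3)}{|z|^n}\ll1+\log^+|j_E|\ll\frac{\log|z|}n,
\]
which is $(b)$.

By $(b)$, a solution as in $(c)$ has $n<c$ or $(1-\varepsilon)(1+c/n^2)\geq1$. Its exponent is therefore bounded, and Lemma \ref{lemDG} concludes.
\end{proof}

\subsection{The signatures $(n,n,n)$, $(n,n,2)$ and $(n,n,3)$}

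\begin{thm}\label{thmnnr}
There is a constant $c=c(A,B,C)$, effective if $n$ is restricted to cube-free integers, such that for $r\in\{2,3,n\}$, every integer solution of
\[
Ax^n+By^n=Cz^r,\qquad\gcd(x,y)=1,\quad|xy|\geq2,\quad z\neq0,
\]
satisfies $n\leq c\log\max(|x|,|y|)$.
\end{thm}

\begin{proof}
Put $a=Ax^n$ and $b=By^n$. We use the classical Frey curves \cite{Ser87,BS,BVY}:
\[
\begin{array}{c|l|l|l}
r&E&c_4&\Delta\\\hline
n&Y^2=X(X-a)(X+b)&16(a^2+ab+b^2)&16a^2b^2(a+b)^2\\
2&Y^2=X^3+2CzX^2+CbX&16C(4a+b)&64C^3ab^2\\
3&Y^2+3CzXY+C^2bY=X^3&9C^3z(9a+b)&27C^8ab^3
\end{array}
\]
In each case, no prime outside $S$ divides both $c_4$ and $\Delta$, and the prime-to-$S$ part of $|\Delta|$ is an $n$-th power $Z^n$. Hence $E$ is of type $(S,n)$. The integer $Z$ divides $(xyz)^2$, $xy^2$ or $xy^3$ respectively, and $|z|\ll\max(|x|,|y|)$ in the first case. So $\log Z\ll\log\max(|x|,|y|)$, and (R2) gives the result if $Z\geq2$.

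If $Z=1$, then $j_E$ lies in a computable finite set. In each case, $j_E$ is a fixed nonconstant rational function of $a/b$, so $(x/y)^n$ lies in a computable finite set as well. As $x/y\notin\{0,\pm1\}$, the exponent is bounded.
\end{proof}

\subsection{Discriminants of curves with one varying bad prime}

For a curve of prime conductor $\ell$, Mestre and Oesterl\'e \cite{MO} proved that the minimal discriminant divides $\ell^5$. When further fixed bad primes are allowed, the general height bounds \cite{MP} give an exponent at $\ell$ which is polynomial in $\ell$, while Szpiro's conjecture predicts a bounded one. We obtain a logarithmic bound.

\begin{cor}
Let $S$ be a finite set of primes. If $E$ over $\Q$ has good reduction outside $S\cup\{\ell\}$ and multiplicative reduction at a prime $\ell\notin S$, then its minimal discriminant satisfies $\ord_\ell(\Delta_{\min})\ll_S\log\ell$.
\end{cor}

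\begin{proof}
Apply (R2) with $n=\ord_\ell(\Delta_{\min})=-\ord_\ell(j_E)$ and $Z=\ell$.
\end{proof}

\end{document}
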